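\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newcommand{\para}{\par\medskip\refstepcounter{subsection}%
\noindent\textbf{\thesubsection.}\ }

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\HR}{\mathrm{HR}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Refined positivity properties for the Hecke algebras\\
of arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
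\maketitle

\noindent{\em Abstract.} We show that for any Coxeter group, the
Kazhdan--Lusztig structure constant $h_{x,y,z}$ remains unimodal after division
by the Poincar\'e polynomial of the parabolic subgroup generated by the right
descents of $x$ which are left descents of $y$. We also prove Marberg's
monotonicity and unimodality conjectures for twisted involutions. The main step
is a proof of the conjecture of Elias and Williamson on the relative
Hodge--Riemann relations for products of any number of Soergel bimodules.

\section{Statement of the problem}

\para
Let $(W,S)$ be a Coxeter system, with length function $l$ and Bruhat order
$\leq$, and write $\cL(x)$, $\cR(x)$ for the left and right descent sets of
$x\in W$. Nothing is lost for our purposes by taking $S$ finite, and we do so.
Put $A=\Z[v,v^{-1}]$ and $q=v^2$. Let $\cH$ be the Hecke algebra of $W$ over
$A$, $(c_x)$ its Kazhdan--Lusztig basis and $P_{x,y}\in\Z[q]$ the
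Kazhdan--Lusztig polynomials \cite{KL}, normalized as in \cite{dC}, and write
$$
c_xc_y=\sum_{z\in W}h_{x,y,z}\,c_z .
$$
We call an element of $A$ {\em unimodal} if it is a (possibly empty) sum of
quantum integers $[n]=v^{n-1}+v^{n-3}+\dots+v^{1-n}$, $n\geq1$, with all $n$ of
the same parity. The following properties have been much studied:
\begin{itemize}
\item[$P_1$:] each $P_{x,y}$ has coefficients $\geq0$;
\item[$P_2$:] each $P_{x,y}-P_{z,y}$ with $x\leq z$ has coefficients $\geq0$;
\item[$P_3$:] each $h_{x,y,z}$ has coefficients $\geq0$;
\item[$P_4$:] each $h_{x,y,z}$ is unimodal.
\end{itemize}

Du Cloux \cite{dC} established $P_2$ and $P_3$ in type $\mathrm{H}_4$ by
computer, and observed $P_4$ there as well. All four are now known for every
Coxeter group. Properties $P_1$ and $P_3$ are due to Elias and Williamson
\cite{EW1}, $P_2$ to Plaza \cite{Pl} (see \cite{BM} for the geometric case),
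and $P_4$ again to Elias and Williamson \cite{EW2}. Analogues for other bases
may be found in \cite{Ba,Go,XZ}. Our purpose is to sharpen these properties for
the Kazhdan--Lusztig basis itself.

\para
Call $I\subset S$ {\em finitary} if the subgroup $W_I$ which it generates is
finite; this is the case for any subset of a descent set. Then let $w_I$ be the
longest element of $W_I$, and put
$$
l_I=l(w_I),\qquad \pi_I=\sum_{w\in W_I}v^{2l(w)-l_I}.
$$

\begin{thm}\label{thm:descents}
Let $W$ be any Coxeter group, $x,y,z\in W$ and $I\subset\cR(x)\cap\cL(y)$. Then
$h_{x,y,z}/\pi_I$ is a unimodal element of $A$.
\end{thm}

The case $I=\emptyset$ is $P_4$. It was known from \cite{W1,EW1} that the
quotient lies in $A$ and has non-negative coefficients. Its unimodality follows
from \cite{Pa} when $W$ is finite and $y=w_S$, and from the relative hard
Lefschetz theorem \cite{BBD} on partial flag varieties when $W$ is
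crystallographic. It is not a formal consequence of the earlier results. For
instance, if $I$ is of type $\mathrm{A}_2$, then $\pi_I(v^2+v^{-2})=[3][4]$ is
unimodal, has a non-negative quotient by $\pi_I$, and even has a unimodal
quotient by $[2]$; yet the theorem excludes it.

\para
Now let $w\mapsto w^*$ be an automorphism of $(W,S)$ of order at most two, and
$\cI=\{w\in W\mid w^*=w^{-1}\}$. Let $\cH'$ be the Hecke algebra with $v$
replaced by $v^2$, and $(C_x)$ its Kazhdan--Lusztig basis. Lusztig and Vogan
\cite{LV1,Lu} have defined an action of $\cH'$ on the free $A$-module $\cM$
with basis $(a_y)_{y\in\cI}$, and a canonical basis
$A_w=v^{-l(w)}\sum_yP^\sigma_{y,w}a_y$ of $\cM$ (see \ref{para:LV}). For
$x\in W$ and $y\in\cI$ write
$$
c_xc_yc_{(x^*)^{-1}}=\sum_{z\in W}\tilde h_{x,y,z}\,c_z,\qquad
C_xA_y=\sum_{z\in\cI}h^\sigma_{x,y,z}\,A_z,
$$
and for $y,z,w\in\cI$ put
$$
P^\pm_{y,w}=\tfrac12(P_{y,w}\pm P^\sigma_{y,w}),\qquad
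h^\pm_{x,y,z}=\tfrac12(\tilde h_{x,y,z}\pm h^\sigma_{x,y,z}).
$$
Our second result says that $P_2$ and $P_4$ hold for the two halves separately.

\begin{thm}\label{thm:twisted}
Let $(W,S,*)$ be arbitrary, $x\in W$ and $y,z,w\in\cI$.

{\em(a)} If $y\leq z$, then $P^\pm_{z,w}$ and $P^\pm_{y,w}-P^\pm_{z,w}$ have
non-negative coefficients.

{\em(b)} Both $h^+_{x,y,z}$ and $h^-_{x,y,z}$ are unimodal.
\end{thm}

These are properties A$'$--D$'$ conjectured by Marberg \cite{M2}, who checked
them in several finite types, including $\mathrm{H}_4$, by extending du Cloux's
program. He also proved all but unimodality for universal Coxeter groups
\cite{M1}. The non-negativity of $P^\pm$ and $h^\pm$ goes back to Lusztig and
Vogan \cite{LV1,LV2}; what we add is monotonicity and unimodality.

\para
Elias and Williamson deduce $P_4$ from a Hodge-theoretic property of the
product of {\em two} indecomposable Soergel bimodules. They conjecture that it
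holds for any number of factors (\cite{EW2}, Conjecture 3.4 and the paragraph
after it), and point out that this is open even for Bott--Samelson bimodules.
We prove the conjecture as Theorem \ref{thm:hodge}, and extend it to singular
Soergel bimodules in Theorem \ref{thm:singular}. Both of our unimodality
statements come from products of three factors.

\section{Methodology}

\para\label{para:linear}
A {\em Lefschetz space} $(V,L)$ is a finite-dimensional graded real vector
space, with a non-degenerate symmetric form such that $\la V^i,V^j\ra=0$ for
$i+j\neq0$, and a self-adjoint operator $L$ of degree $2$. An element
$a\in V^{-i}$, $i\geq0$, is {\em primitive} if $L^{i+1}a=0$. For $n\in\Z$, we
say that $(V,L)$ satisfies $\HR(n)$ if:
\begin{itemize}\itemsep0pt
\item[--] $V^i=0$ unless $i\equiv n\bmod2$;
\item[--] $L^i:V^{-i}\to V^i$ is bijective for all $i\geq0$ (hard Lefschetz);
\item[--] $(-1)^{(n-i)/2}\la a,L^ia\ra>0$ for every non-zero primitive
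$a\in V^{-i}$.
\end{itemize}
The graded dimension of $V$ is then unimodal. Changing the sign of the form
replaces $n$ by $n\pm2$. We shall use the following standard consequences of
the decomposition of $V$ into strings $a,La,\dots,L^ia$ with $a$ primitive
(cf.\ \cite{EW1}, section 2).

\smallskip
(a) Property $\HR(n)$ is stable under orthogonal sums. If $(V,L)$ and $(V',L')$
satisfy $\HR(n)$ and $\HR(n')$, then $(V\otimes V',L\otimes1+1\otimes L')$
satisfies $\HR(n+n')$.

(b) Property $\HR(n)$ is an open condition on the form and the operator. In a
continuous family of Lefschetz spaces over an interval, all satisfying hard
Lefschetz, it holds everywhere as soon as it holds at one point.

(c) Property $\HR(n)$ passes to any $L$-stable graded subspace on which the
form is non-degenerate.

(d) Let $V^\flat=V/\ker L$, graded so that the projection $p:V\to V^\flat$ has
degree $1$, with the form $\la pa,pb\ra=\la a,Lb\ra$. Then $(V^\flat,L)$ is a
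Lefschetz space. It satisfies $\HR(n-1)$ if $(V,L)$ satisfies $\HR(n)$, since
each string simply loses its last element.

\para\label{para:soergel}
We follow the conventions of \cite{EW2}, section 2. Let $\hh$ be Soergel's real
reflection faithful representation of $W$ \cite{So}, with linearly independent
roots $\alpha_s$ and coroots $\alpha_s^\vee$. Let $R$ be the ring of polynomial
functions on $\hh$, with $\hh^*$ in degree $2$, and $\RR=R/R_+$ its quotient by
the elements of positive degree. Put $\partial_sf=(f-sf)/\alpha_s$. A weight
$\lambda\in\hh^*$ is {\em dominant regular} if $\lambda(\alpha_s^\vee)>0$ for
all $s\in S$.

Shifts are given by $B(1)^i=B^{i+1}$, and $BB'$ stands for $B\otimes_RB'$. The
{\em Soergel bimodules} are obtained from $R$ and the
$B_s=R\otimes_{R^s}R(1)$ by taking products, sums, shifts and summands. By a
morphism we mean a homogeneous bimodule map of any degree, and $\Hom$ is the
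graded space which these span. Up to shift, the indecomposable objects are the
self-dual bimodules $B_x$, $x\in W$. The lowest non-zero degree in $B_x$ is
$-l(x)$, and that component is a line. By \cite{So,EW1}, the $B_x$ multiply
like the $c_x$, and
\begin{equation}\label{eq:hom}
\text{a morphism $B_x\to B_y$ of degree $\leq0$ is zero, or $x=y$ and it is a
scalar.}
\end{equation}

A {\em polarization} of $B$ is a symmetric pairing $B\times B\to R$ of degree
$0$, bilinear and perfect for the right action of $R$, for which the left
action of $R$ is self-adjoint. A morphism $f$ of polarized bimodules has an
adjoint $f^*$ of the same degree. Products are polarized by
\begin{equation}\label{eq:product}
\la b\otimes b',c\otimes c'\ra=\la\,\la b,c\ra\, b',c'\ra,
\end{equation}
and then $(f\otimes g)^*=f^*\otimes g^*$. Each $B_x$ carries its {\em
intersection form}: the polarization, unique up to a positive scalar, such that
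$\la b,\lambda^{l(x)}b\ra>0$ for $b\neq0$ of degree $-l(x)$ and $\lambda$
dominant regular. On $B_s$ it is
$\la f\otimes g,f'\otimes g'\ra=\partial_s(ff')gg'$.

\para\label{para:perverse}
By (\ref{eq:hom}), a Soergel bimodule $B$ has a canonical increasing split
filtration, the {\em perverse filtration}, whose $i$-th subquotient $\gr_iB$ is
a sum of bimodules $B_z(-i)$. One writes
$$
\gr B=\bigoplus_{z\in W}H_z(B)\otimes_\RR B_z ,
$$
where $H_z(B)$ is a graded vector space whose component $H^i_z(B)$ contributes
to $\gr_iB$. A morphism $f$ of degree $d$ raises the filtration by at most $d$,
and induces maps $H_z(f)$ of degree $d$. Left and right multiplication by
elements of $\hh^*$ induce zero. For any polarization, the $i$-th and $j$-th
steps of the filtration are orthogonal when $i+j<0$. The resulting pairings of
$\gr_iB$ with $\gr_{-i}B$ polarize $\gr B$, as the orthogonal sum of the
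products of a non-degenerate form on $H_z(B)$ by the intersection form on
$B_z$. For these forms, $H_z(f^*)=H_z(f)^*$.

Our starting point is the following pair of theorems, in which $\lambda$ is any
dominant regular weight.
\begin{itemize}
\item[(G)] (\cite{EW1}, Theorems 1.3 and 1.4.) The space $B_z\otimes_R\RR$,
with left multiplication by $\lambda$, satisfies $\HR(l(z))$.
\item[(R)] (\cite{EW2}, Theorem 3.3.) The space $H_z(B_xB_y)$, with the
operator induced by $b\otimes b'\mapsto b\otimes\lambda b'$, satisfies
$\HR(l(x)+l(y)-l(z))$.
\end{itemize}
The induction in \cite{EW2} also covers the products $B_xB_sB_y$ with $s\in S$.

\begin{thm}\label{thm:hodge}
Let $x_1,\dots,x_m\in W$, $Y=B_{x_1}\cdots B_{x_m}$ and $l=\sum_jl(x_j)$. Let
$\lambda_1,\dots,\lambda_m$ be dominant regular, and define $L$ on $Y$ by
\begin{equation}\label{eq:L}
L(b_1\otimes\dots\otimes b_m)=
\sum_{j=1}^mb_1\otimes\dots\otimes\lambda_jb_j\otimes\dots\otimes b_m .
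\end{equation}

{\em(a)} For all $z\in W$, $(H_z(Y),L)$ satisfies $\HR(l-l(z))$.

{\em(b)} $(Y\otimes_R\RR,L)$ satisfies $\HR(l)$.
\end{thm}

Part (a), in which $\lambda_1$ plays no role, is the conjecture of Elias and
Williamson.

\para
We shall add the factors one at a time, and record what is known about the
previous ones in a functor. Let $\Phi$ be an $\RR$-linear functor from Soergel
bimodules to finite-dimensional graded vector spaces, preserving the degrees of
morphisms. Suppose given operators $L$ on the $\Phi(B)$ which commute with all
$\Phi(f)$, and, for each polarization of $B$, a form making $(\Phi(B),L)$ a
Lefschetz space. We say that $(\Phi,L)$ is {\em admissible of weight $n$} if:
\begin{itemize}\itemsep0pt
\item[(i)] $\Phi(f^*)=\Phi(f)^*$ for every morphism $f$ of polarized bimodules;
\item[(ii)] $\Phi$ sends right multiplication by any element of $\hh^*$ to zero;
\item[(iii)] $(\Phi(B_z),L)$ satisfies $\HR(n+l(z))$ for all $z\in W$.
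\end{itemize}

\begin{prop}\label{prop:step}
Let $(\Phi,L)$ be admissible of weight $n$, let $x,y\in W$ and let $\lambda$ be
dominant regular. Let $\eta$ be the endomorphism
$b\otimes b'\mapsto b\otimes\lambda b'$ of $B_xB_y$, and $N=\Phi(\eta)$. Then
$(\Phi(B_xB_y),L+tN)$ satisfies $\HR(n+l(x)+l(y))$ for all $t>0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
The proposition shows that $B\mapsto\Phi(B_xB)$, with the operator $L+N$, is
admissible of weight $n+l(x)$; conditions (i) and (ii) are clearly inherited.
The functor $H_z$, with $L=0$, is admissible of weight $-l(z)$. The functor
$B\mapsto B\otimes_R\RR$, with left multiplication by $\lambda_1$, is
admissible of weight $0$ by (G). Starting from either one, apply the
construction with $(x,\lambda)=(x_1,\lambda_2),\dots,(x_{m-1},\lambda_m)$ in
turn, and evaluate the resulting functor at $B_{x_m}$.
\end{proof}

\para
The general plan for proving the proposition is that of \cite{dCM,EW1,EW2}: the
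signs are found in a limit, and hard Lefschetz is obtained by factoring the
operator through spaces where the signs are already known. The difficulty is
that the factorization used in \cite{EW2} applies to a weight standing next to
an outer factor, so that it handles $N$ but not $L$. We factor $L$ through the
quotient by its own kernel instead. This quotient need not come from a product
of Soergel bimodules, but by \ref{para:linear}(d),
\begin{equation}\label{eq:flat}
\text{$\Phi^\flat:B\mapsto\Phi(B)^\flat$ is admissible of weight $n-1$,}
\end{equation}
so we may argue by induction over all admissible functors at once. The passage
from $V$ to $V^\flat$ is the simplest case of the descent lemma of Cattani,
Kaplan and Schmid \cite{CKS}. A related abstract framework is that of Amini,
Huh and Larson \cite{AHL}, who derive relative statements from a global one
such as \ref{thm:hodge}(b), which they take as a hypothesis.

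\section{Verification of the inductive step}

The first lemma is a form of the factorization in \cite{EW1,W2,EW2}. We need no
injectivity statement, and so can prove it without Rouquier complexes.

\begin{lem}\label{lem:factor}
Let $y\in W$ and let $\lambda$ be dominant regular. There are finitely many
morphisms $d_j:B_y\to B_{y_j}$ of degree $1$, with $l(y)-l(y_j)$ odd and
positive, such that for all $b\in B_y$
$$
\lambda b-b\,y^{-1}(\lambda)=\sum_j\varepsilon_j\,d_j^*d_j(b),\qquad
\varepsilon_j=(-1)^{(l(y)-1-l(y_j))/2}.
$$
\end{lem}

\begin{proof}
We begin with two remarks. First, the multiplication map $\delta:B_s\to R$ has
degree $1$, and $\delta^*(1)=\frac12(\alpha_s\otimes1+1\otimes\alpha_s)$. Hence
for $\mu\in\hh^*$ and $b\in B_s$,
\begin{equation}\label{eq:rankone}
\mu b-b\,s(\mu)=\mu(\alpha_s^\vee)\,\delta^*\delta(b),
\end{equation}
as one checks for $\mu=\alpha_s$ and for $\mu$ fixed by $s$. Second, if $us>u$,
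the spaces $H_z(B_uB_s)$ are concentrated in degree $0$. So by (R), $B_uB_s$ is
an orthogonal sum of bimodules $B_z$, $z\leq us$, each carrying
$(-1)^{(l(u)+1-l(z))/2}$ times its intersection form.

We use induction on $l(y)$; for $y=e$ the sum is empty. Let $y=y's>y'$. The
second remark gives $\iota:B_y\to B_{y'}B_s$ of degree $0$ with
$\iota^*\iota=1$. Let $d'_k:B_{y'}\to B_{u_k}$ and $\varepsilon'_k$ be the data
for $y'$. Put
$$
d=(1\otimes\delta)\iota,\qquad e_k=(d'_k\otimes1)\iota,\qquad
c=\lambda(y'\alpha_s^\vee)>0 .
$$
Applying the lemma for $y'$, and then (\ref{eq:rankone}) with
$\mu=y'^{-1}(\lambda)$, we get
$$
\lambda b-b\,y^{-1}(\lambda)=c\,d^*d(b)+\sum_k\varepsilon'_k\,e_k^*e_k(b).
$$
The first term has the required form, with the map $\sqrt c\,d:B_y\to B_{y'}$.

Fix $k$ and put $u=u_k$. If $us>u$, decompose $B_uB_s$ as in the second remark.
The components $B_y\to B_z$ of $e_k$ have $l(z)\leq l(u)+1<l(y)$, and
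contribute with the correct sign
$\varepsilon'_k(-1)^{(l(u)+1-l(z))/2}=(-1)^{(l(y)-1-l(z))/2}$.

If $us<u$, then $B_uB_s\simeq B_u(1)\oplus B_u(-1)$. The second component of
$e_k$ amounts to a morphism $B_y\to B_u$ of degree $0$, which vanishes by
(\ref{eq:hom}). So $e_k$ factors through a morphism $\kappa:B_u\to B_uB_s$ of
degree $-1$. Now $\kappa^*\kappa$ is an endomorphism of $B_u$ of degree $-2$,
hence is zero, and $e_k^*e_k=0$.
\end{proof}

\begin{lem}\label{lem:small}
The conclusion of Proposition \ref{prop:step} holds for all sufficiently small
$t>0$.
\end{lem}

\begin{proof}
Put $E=B_xB_y$ and $U_z=H_z(E)$. Choose a splitting of the perverse filtration,
and use it to identify $E$ with $\gr E=\bigoplus_zU_z\otimes B_z$; write $E_i$
for $\gr_iE$. Besides its own polarization and the operator $\eta$, the
bimodule $E$ now has the polarization $\la\,,\ra_0$ of $\gr E$ and the operator
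$\eta_0=\bigoplus_zH_z(\eta)\otimes1$. Define an automorphism $g$ of $E$ by
$\la b,b'\ra=\la b,gb'\ra_0$. By \ref{para:perverse},
$$
(g-1)E_i\subset\bigoplus_{j<i}E_j,\qquad
(\eta-\eta_0)E_i\subset\bigoplus_{j<i+2}E_j .
$$
For $\tau>0$, let $k_\tau$ be the automorphism of $E$ acting by $\tau^i$ on
$E_i$. It preserves $\la\,,\ra_0$, and as $\tau\to0$,
$$
g_\tau:=k_\tau^{-1}gk_\tau\to1,\qquad
\eta_\tau:=\tau^2k_\tau^{-1}\eta k_\tau\to\eta_0 ,
$$
in the finite-dimensional spaces of endomorphisms of degrees $0$ and $2$.

By (i), applied to the identity map between the two polarizations of $E$, the
corresponding forms on $\Phi(E)$ are related by
$\la a,a'\ra=\la a,\Phi(g)a'\ra_0$. Since $\Phi(k_\tau)$ commutes with $L$, it
pulls back the form $\la\,,\ra$ and the operator $L+\tau^2N$ to the form
$\la\,\cdot\,,\Phi(g_\tau)\,\cdot\,\ra_0$ and the operator $L+\Phi(\eta_\tau)$.
These tend to $\la\,,\ra_0$ and $L+\Phi(\eta_0)$.

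By (i) again, applied to the inclusions $b\mapsto u\otimes b$ of $B_z$ in $E$,
this limit is the orthogonal sum of the tensor products of Lefschetz spaces
$$
(U_z,H_z(\eta))\otimes(\Phi(B_z),L).
$$
It satisfies $\HR(n+l(x)+l(y))$ by (R), (iii) and \ref{para:linear}(a). We
conclude by \ref{para:linear}(b).
\end{proof}

\para{\em Proof of Proposition \ref{prop:step}.}
Fix $x$ and $\lambda$. We treat all admissible functors simultaneously, by
induction on $l(y)$ and, for a given $y$, on the dimension of $V=\Phi(B_xB_y)$.
We may assume $V\neq0$. Let $t>0$, and put $r=n+l(x)+l(y)$ and $\Lambda=L+tN$.
By Lemma \ref{lem:small} and \ref{para:linear}(b), it is enough to show that
$\Lambda$ satisfies hard Lefschetz for each $t$. As $\dim V^{-i}=\dim V^i$,
this means that $\Lambda^i$ is injective on $V^{-i}$ for all $i\geq1$ with
$i\equiv r\bmod2$.

Take $d_j$, $y_j$, $\varepsilon_j$ from Lemma \ref{lem:factor}, and put
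$$
V_j=\Phi(B_xB_{y_j}),\qquad D_j=\Phi(1\otimes d_j):V\to V_j .
$$
Let $p$ be the projection of $V$ onto $V^\flat=V/\ker L=\Phi^\flat(B_xB_y)$.
The spaces $V_j$ and $V^\flat$ have their own operators $L+tN$, which we also
denote by $\Lambda$. The maps $D_j$ and $p$ have degree $1$ and commute with
$\Lambda$. By the induction on $l(y)$, $(V_j,\Lambda)$ satisfies
$\HR(r-l(y)+l(y_j))$. Since $L$ is nilpotent, $\dim V^\flat<\dim V$; so by
(\ref{eq:flat}) and the induction on the dimension, $(V^\flat,\Lambda)$
satisfies $\HR(r-1)$.

Lemma \ref{lem:factor}, with (i) and (ii), gives
\begin{equation}\label{eq:N}
N=\sum_j\varepsilon_jD_j^*D_j .
\end{equation}
Let $a\in V^{-i}$ satisfy $\Lambda^ia=0$. Then $pa$ and the $D_ja$ have degree
$-(i-1)$ and are killed by $\Lambda^i$, so they are primitive. Writing
$\Lambda^i=(L+tN)\Lambda^{i-1}$, we find
$$
0=\la a,\Lambda^ia\ra=\la pa,\Lambda^{i-1}pa\ra
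+t\sum_j\varepsilon_j\la D_ja,\Lambda^{i-1}D_ja\ra .
$$
Unless $pa=0$, the first term is non-zero, of sign $(-1)^{(r-i)/2}$. Unless
$D_ja=0$, the term of index $j$ is non-zero, of sign
$$
(-1)^{(l(y)-1-l(y_j))/2}\,(-1)^{(r-l(y)+l(y_j)-i+1)/2}=(-1)^{(r-i)/2}.
$$
All these signs agree, so $pa=0$ and $D_ja=0$ for all $j$. Thus $La=0$, and
$Na=0$ by (\ref{eq:N}). But then $a$ is killed by $L+t'N$ for every $t'$. Since
$a$ has negative degree, Lemma \ref{lem:small} forces $a=0$. \qed

\section{The case of common descents}

\para
For finitary $I$, let $R^I$ be the ring of $W_I$-invariants, and
$\partial_I:R\to R^I$ the composite of the $\partial_s$ along a reduced
expression of $w_I$. We recall some classical facts (cf.\ \cite{W1}). The
$R^I$-module $R$ is free, with a basis in degrees $2l(w)$, $w\in W_I$. The
pairing $\partial_I(ff')$ is perfect, and
$\partial_I\circ w_I=(-1)^{l_I}\partial_I$. One has
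$B_{w_I}=R\otimes_{R^I}R(l_I)$. Since $\partial_I(\lambda^{l_I})>0$ for
$\lambda$ dominant regular, we may take
$\la f\otimes g,f'\otimes g'\ra=\partial_I(ff')gg'$ as its intersection form.

Let $I\subset\cL(x)$ and $J\subset\cR(x)$. By Williamson (\cite{W1}, 7.4), the
indecomposable {\em singular} Soergel bimodule attached to $W_IxW_J$ is a
graded $(R^I,R^J)$-bimodule $M$ such that, for a suitable choice of its shift,
\begin{equation}\label{eq:induce}
B_x\simeq R\otimes_{R^I}M\otimes_{R^J}R\,(l_I).
\end{equation}
By a {\em form} on $M$ we mean a homogeneous symmetric pairing
$\beta:M\times M\to R^J$, bilinear over $R^J$, for which $R^I$ acts by
self-adjoint operators. It induces a form of the same degree on $B_x$,
$$
\tilde\beta(f\otimes b\otimes g,f'\otimes b'\otimes g')=
\beta(\partial_I(ff')b,b')\,gg',
$$
which is non-zero if $\beta$ is.

There is a form $\beta$ for which $\tilde\beta$ is the intersection form.
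Indeed, the pairing
$(b,b')\mapsto\la f\otimes b\otimes1,1\otimes b'\otimes1\ra$ is non-zero for
some $f$ in a homogeneous basis of $R$ over $R^I$, and its degree is
$\deg f-2l_I\leq0$. Composing it with a suitable coordinate function
$R\to R^J$, we get a non-zero form $\beta$ of degree $\leq0$. By (\ref{eq:hom})
and the self-duality of $B_x$, $\tilde\beta$ is a non-zero multiple of the
intersection form, and we rescale. We always give $M$ this form.

\para
Let $x_1,\dots,x_m\in W$, and let $I_1,\dots,I_{m+1}\subset S$ satisfy
$I_j\subset\cL(x_j)$ and $I_{j+1}\subset\cR(x_j)$ for $1\leq j\leq m$, with
$I_{m+1}=\emptyset$. Let $M_j$ be the $(R^{I_j},R^{I_{j+1}})$-bimodule attached
to $x_j$, and put
$$
X=M_1\otimes_{R^{I_2}}M_2\otimes_{R^{I_3}}\cdots\otimes_{R^{I_m}}M_m,\qquad
l=\sum_jl(x_j),\qquad d=\sum_jl_{I_j}.
$$
Formula (\ref{eq:product}) defines an $R$-valued form on $X$. For each $j$, let
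$\lambda_j\in\hh^*$ be such that $\lambda_j(\alpha_s^\vee)$ is zero for
$s\in I_j$ and positive for $s\notin I_j$. Then $\lambda_j\in R^{I_j}$, so
(\ref{eq:L}) defines an operator $L$ on $X$.

\begin{thm}\label{thm:singular}
{\em(a)} If $I_1=\emptyset$, then $X$ is a polarized Soergel bimodule, and
$(H_z(X),L)$ satisfies $\HR(l-d-l(z))$ for all $z\in W$.

{\em(b)} For any $I_1$, $(X\otimes_R\RR,L)$ satisfies $\HR(l-d)$.
\end{thm}

For $m=1$, part (b) is due to Patimo \cite{Pa}. The weights $\lambda_j$ lie on
walls, where Theorem \ref{thm:hodge} does not apply. The idea is to embed $X$
in a longer product, in such a way that two regular weights add up to
$\lambda_j$ on the image.

\begin{proof}
Consider
$$
Y=B_{w_{I_1}}B_{x_1}B_{w_{I_2}}B_{x_2}\cdots B_{w_{I_m}}B_{x_m}.
$$
For finitary $I$, let $Q_I=R\otimes_{R^I}R(2l_I)$. This is a free $R^I$-module,
with the perfect $R^I$-valued form
$\la f\otimes g,f'\otimes g'\ra=\partial_I(ff')\partial_I(gg')$. Substituting
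(\ref{eq:induce}) in the definition of $Y$ gives
$$
Y=Q_{I_1}\otimes M_1\otimes Q_{I_2}\otimes M_2\otimes\dots\otimes
Q_{I_m}\otimes M_m ,
$$
where the tensor products adjacent to $Q_{I_j}$ are over $R^{I_j}$. The
polarization of $Y$ is the form obtained from these factors by
(\ref{eq:product}): one operator $\partial_{I_j}$ comes from $B_{w_{I_j}}$, and
the other from $B_{x_j}$.

A choice of homogeneous bases of the $Q_{I_j}$ expresses $Y$ as a direct sum of
shifts of $X$. If we use the dual bases in the second argument of the form, the
map from $Y$ to its dual becomes a direct sum of copies of the map from $X$ to
its dual. So $X$ is a free right $R$-module with a perfect form, and it is a
Soergel bimodule if $I_1=\emptyset$.

Fix $j$, and write $I=I_j$. Let $(f_k)$ and $(f_k^\vee)$ be homogeneous bases
of $R$ over $R^I$, dual with respect to $\partial_I$, and put
$$
\gamma_j=\sum_kf_k\otimes w_I(f_k^\vee)\in Q_I .
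$$
This element has degree $0$. The usual identity
$\sum ff_k\otimes f_k^\vee=\sum f_k\otimes ff_k^\vee$ gives
\begin{equation}\label{eq:gamma}
(f\otimes1)\gamma_j=(1\otimes w_If)\gamma_j\qquad(f\in R).
\end{equation}
The Gram matrices of two dual bases are inverse to each other, so
\begin{equation}\label{eq:norm}
\la\gamma_j,\gamma_j\ra=(-1)^{l_I}\sum_{k,k'}
\partial_I(f_kf_{k'})\,\partial_I(f_k^\vee f_{k'}^\vee)=(-1)^{l_I}|W_I| .
\end{equation}
Let $\sigma$ be the sum of the positive roots of $W_I$, so that
$w_I\sigma=-\sigma$ and $\sigma(\alpha_s^\vee)=2$ for $s\in I$. For small
$\epsilon>0$, the weight $\mu_j=\frac12\lambda_j+\epsilon\sigma$ is dominant
regular, and $\mu_j+w_I\mu_j=\lambda_j$. Hence by (\ref{eq:gamma}),
\begin{equation}\label{eq:sum}
(\mu_j\otimes1+1\otimes\mu_j)\gamma_j=\lambda_j\gamma_j .
\end{equation}

Let $L_Y$ be the operator of Theorem \ref{thm:hodge} on $Y$, with the weight
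$\mu_j$ in front of both $B_{w_{I_j}}$ and $B_{x_j}$. It is the sum of the
multiplications by $\mu_j\otimes1+1\otimes\mu_j$ on the $Q_{I_j}$. The map
$$
\iota:X\to Y,\qquad b_1\otimes\dots\otimes b_m\mapsto
\gamma_1\otimes b_1\otimes\dots\otimes\gamma_m\otimes b_m
$$
is a morphism of $(R^{I_1},R)$-bimodules of degree $0$. By (\ref{eq:sum}) it
satisfies $L_Y\iota=\iota L$, and by (\ref{eq:norm}) it multiplies the form by
a non-zero constant of sign $(-1)^d$.

So in case (a), $H_z(\iota)$ identifies $H_z(X)$, up to this constant, with a
non-degenerate $L_Y$-stable subspace of $H_z(Y)$. By Theorem \ref{thm:hodge}
and \ref{para:linear}(c), that subspace satisfies $\HR(l+d-l(z))$. Removing the
sign $(-1)^d$ gives (a). The same argument applied to $\iota\otimes_R\RR$
gives (b).
\end{proof}

\para{\em Proof of Theorem \ref{thm:descents}.}
Take $m=2$, $(x_1,x_2)=(x,y)$, $I_1=\emptyset$ and $I_2=I$. By
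(\ref{eq:induce}),
$$
B_xB_y\simeq M_1\otimes_{R^I}R\otimes_{R^I}M_2\,(l_I)\simeq
\bigoplus_{w\in W_I}X(l_I-2l(w)).
$$
Therefore $h_{x,y,z}/\pi_I$ is the graded dimension of $H_z(X)$, which is
unimodal by Theorem \ref{thm:singular}(a). \qed

\section{The case of twisted involutions}

\para\label{para:LV}
We recall the structure of $\cM$ from \cite{LV1,Lu} (see also \cite{M2}, 1.3).
Each $s\in S$ partitions $\cI$ into pairs $y<y'$ of two kinds. In the first,
$y'=sys^*$ and $l(y')=l(y)+2$; in the second, $y'=sy=ys^*$. For $f,f'\in A$,
\begin{equation}\label{eq:action}
C_s(fa_y+f'a_{y'})=
\begin{cases}
(q^{-1}f+qf')(a_y+a_{y'})&\text{(first kind)},\\
((1+q^{-1})f+(q-1)f')(a_y+a_{y'})&\text{(second kind)}.
\end{cases}
\end{equation}
There is a unique bar involution on $\cM$ compatible with that of $\cH'$ and
fixing $a_e$. The element $A_w$ is the unique bar-invariant
$v^{-l(w)}\sum_{y\leq w}P^\sigma_{y,w}a_y$ with $P^\sigma_{w,w}=1$ and, for
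$y<w$, $P^\sigma_{y,w}\in\Z[q]$ of degree at most $\frac12(l(w)-l(y)-1)$.

We need to interpret $P^\sigma$ and $h^\sigma$ as traces on Soergel bimodules.
This construction is due to Lusztig and Vogan \cite{LV2}. As our results depend
on the exact signs, we include a proof of the version we use (Proposition
\ref{prop:LV}).

\para\label{para:stalks}
Let $R_y$ be the left module $R$, on which $f\in R$ acts on the right as
multiplication by $y(f)$. For a Soergel bimodule $B$, let $E_y(B)$ be the space
of linear forms on $B$ obtained by composing an element of $\Hom(B,R_y)$ with
the augmentation $R_y\to\RR$. We use the following results of Soergel
(\cite{So}, Theorem 5.15 and section 6), combined with \cite{EW1}.

\smallskip
(a) All morphisms $B\to R_y$ factor through one quotient of $B$, which is a sum
of shifts of $R_y$. Hence $\Hom(B,R_y)$ is a free $R$-module, whose reduction
modulo $R_+$ is $E_y(B)$. Moreover
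$\sum_i\dim E_y(B_w)^i\,v^{-i}=v^{-l(w)}P_{y,w}$.

(b) Suppose that a graded bimodule $F$ has a finite increasing filtration whose
$i$-th subquotient $F_i$ is a finite sum of shifts of $R_y$'s with $l(y)=i$.
Then the induced filtration of $\Hom(B,F)$ has subquotients $\Hom(B,F_i)$.
(This follows from left exactness and Soergel's formula for the graded rank of
$\Hom(B,F)$.)

\smallskip
If $y<z=ty$ for a reflection $t$ with root $\alpha_t$, let
$$
O_{y,z}=\{(f,g)\in R_y\oplus R_z\mid f\equiv g\bmod\alpha_t\}.
$$
It has the sub-bimodule $\alpha_tR_y\simeq R_y(-2)$, with quotient $R_z$. By
(b), any morphism $B\to R_z$ lifts to $O_{y,z}$, and the two components of a
lift have the same augmentation. Since such relations generate the Bruhat
order,
\begin{equation}\label{eq:nested}
E_z(B)\subset E_y(B)\qquad\text{whenever $y\leq z$}.
\end{equation}
This is in substance the argument for $P_2$ in \cite{BM}. What matters here is
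that the inclusion involves no choices.

\para
The involution $*$ may be lifted to $\hh$, and so to $R$, in such a way that it
permutes the simple roots and coroots as it permutes $S$. Indeed, let $U$ be
the span of the coroots, $U_0$ the radical of its Coxeter form, and choose a
$*$-stable complement to $U_0$ in $U$; Soergel's representation is then built
on $U\oplus\Hom_\RR(U_0,\RR)$ with no further choice. From now on a star refers
to this involution.

A {\em flip} of a graded bimodule $B$ is a linear involution $\varphi$ of
degree $0$ such that $\varphi(fbg)=g^*\varphi(b)f^*$ for $f,g\in R$. For
$y\in\cI$, the ring automorphism $\psi_y(f)=y(f^*)$ is the unique flip of $R_y$
fixing $1$.

Let $B^\sharp$ be $B$ with the new action $f\cdot b\cdot g=g^*bf^*$. The
operation $\sharp$ reverses products and takes $B_s$ to $B_{s^*}$, so
$B_x^\sharp\simeq B_{(x^*)^{-1}}$. By (\ref{eq:hom}), for $w\in\cI$ the
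bimodule $B_w$ therefore has a unique flip $\varphi_w$ which is the identity in
degree $-l(w)$. We always use this one. If $B$ has a flip $\varphi$ and $M$ is
any graded bimodule, we give
$$
M\circ B:=MBM^\sharp
$$
the flip $a\otimes b\otimes c\mapsto c\otimes\varphi(b)\otimes a$.

A flip $\varphi$ of a Soergel bimodule $B$ preserves the perverse filtration,
and exchanges the components of $\gr B$ of indices $z$ and $(z^*)^{-1}$. For
$z\in\cI$, it acts on $H_z(B)\otimes B_z$ as $\theta\otimes\varphi_z$, where
$\theta$ is an involution of $H_z(B)$. Put
$$
t_z(B)=\sum_i\tr(\theta,H^i_z(B))\,v^i .
$$

\begin{lem}\label{lem:eigen}
Let $x\in W$ and $y,z\in\cI$. The two eigenspaces of $\theta$ on
$H_z(B_x\circ B_y)$ have unimodal graded dimensions. In particular,
$t_z(B_x\circ B_y)$ is invariant under $v\mapsto v^{-1}$.
\end{lem}

\begin{proof}
If $\lambda$ is dominant regular, so is $\lambda^*$. The operator
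$$
a\otimes b\otimes c\mapsto
a\otimes\lambda b\otimes c+a\otimes b\lambda^*\otimes c
$$
commutes with the flip. By Theorem \ref{thm:hodge}(a) for
$(x,y,(x^*)^{-1})$, it satisfies hard Lefschetz on $H_z(B_x\circ B_y)$, hence
on each eigenspace.
\end{proof}

The symmetry forces the two weights to be of the same size. Iterating (R), as
in Lemma \ref{lem:small}, would only cover the case where one of them is much
smaller than the other.

\para
For a graded space $V$ with an involution, let $\Tr V$ be the sum over $i$ of
$v^{-i}$ times the trace on $V^i$. Let $B$ be a Soergel bimodule with a flip
$\varphi$. For any bimodule $F$ with a flip $\psi$, the space $\Hom(B,F)$ has
the involution $f\mapsto\psi f\varphi$. For $F=R_y$, $y\in\cI$, this induces on
$E_y(B)$ the transpose of $\varphi$. Define
$$
e_y(B)=\Tr E_y(B),\qquad\chi(B)=\sum_{y\in\cI}e_y(B)\,a_y\in\cM .
$$
Choosing a stable graded complement to $R_+\Hom(B,R_y)$, we see from
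\ref{para:stalks}(a) that
\begin{equation}\label{eq:Z}
\Tr\Hom(B,R_y)=e_y(B)Z_y,\qquad Z_y=\det(1-q^{-1}\psi_y)^{-1},
\end{equation}
the determinant being taken on the linear forms. The perverse filtration is
split and stable under $\varphi$, and two summands exchanged by a flip
contribute nothing to a trace. Therefore
\begin{equation}\label{eq:decompose}
\chi(B)=\sum_{z\in\cI}t_z(B)\,\chi(B_z).
\end{equation}

\begin{prop}[cf.\ \cite{LV2}]\label{prop:LV}
{\em(a)} For $x\in W$, and any Soergel bimodule $B$ with a flip,
$\chi(B_x\circ B)=C_x\chi(B)$.

{\em(b)} For $w\in\cI$, $\chi(B_w)=A_w$.
\end{prop}

\begin{proof}
(a) We have $(MM')\circ B\simeq M\circ(M'\circ B)$. Also $\chi(M\circ B)$ is
additive in $M$, because the flip exchanges the cross terms. For $sx>x$, the
product $B_sB_x$ decomposes without shifts, in the same way as $C_sC_x$. So by
induction we may assume that $x=s\in S$.

Then $B_s\circ B=R\otimes_{R^s}B\otimes_{R^{s^*}}R(2)$, with the flip
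$f\otimes b\otimes g\mapsto g^*\otimes\varphi(b)\otimes f^*$. Let $y<y'$ be a
pair as in \ref{para:LV}, and $u\in\{y,y'\}$. Both $\Hom(B_s\circ B,R_u)$ and
$\Hom(B,B_s\circ R_u)$ are identified, with the same shift, with the space of
$(R^s,R^{s^*})$-bimodule maps $B\to R_u$. For the first one restricts to
$1\otimes B\otimes1$; for the second one composes with
$\partial_s\otimes1\otimes\partial_{s^*}$. Both identifications respect the
involutions, so
\begin{equation}\label{eq:adj}
e_u(B_s\circ B)\,Z_u=\Tr\Hom(B,B_s\circ R_u).
\end{equation}

Suppose that the pair is of the first kind. Use the standard exact sequence
$0\to R(-1)\to B_s\to R_s(1)\to0$ if $u=y$, and
$0\to R_s(-1)\to B_s\to R(1)\to0$ if $u=y'$. In both cases we get a flip-stable
filtration of $B_s\circ R_u$ with successive subquotients
$$
R_y(-2),\qquad R_{sy}\oplus R_{ys^*},\qquad R_{y'}(2).
$$
The flip exchanges the two middle summands. It fixes the generators of the
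outer terms, which have the form $a\otimes1\otimes a$. By \ref{para:stalks}(b)
and (\ref{eq:Z}), the right side of (\ref{eq:adj}) is thus
$q^{-1}e_y(B)Z_y+q\,e_{y'}(B)Z_{y'}$. As $\psi_{y'}=s\psi_ys$, we have
$Z_y=Z_{y'}$, and we obtain the first line of (\ref{eq:action}).

Suppose that the pair is of the second kind, so that
$y(\alpha_{s^*})=\alpha_s$. Put $\epsilon=1$ if $u=y$ and $\epsilon=-1$ if
$u=y'$. Then $\psi_u(\alpha_s)=\epsilon\alpha_s$, while $\psi_y$ and
$\psi_{y'}=s\psi_y$ preserve $R^s$ and agree on it. Hence
$Z_u=Z/(q-\epsilon)$, with $Z$ independent of $u$. As an
$(R^s,R^{s^*})$-bimodule, $R_u=R^s\oplus R^s\alpha_s$, and the map
$$
R\otimes_{R^s}R^s\otimes_{R^{s^*}}R\to O_{y,y'},\qquad
f\otimes1\otimes g\mapsto(f\,y(g),\,f\,y'(g))
$$
is an isomorphism which takes the flip to $(\psi_y,\psi_{y'})$. So
$B_s\circ R_u\simeq O_{y,y'}(2)\oplus O_{y,y'}$, with the flip multiplied by
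$\epsilon$ on the second summand. Since $\psi_y$ fixes the generator of
$\alpha_sR_y\subset O_{y,y'}$, formula (\ref{eq:adj}) becomes, after division
by $Z$,
$$
\frac{e_u(B_s\circ B)}{q-\epsilon}=(q+\epsilon)
\left(\frac{q^{-1}e_y(B)}{q-1}+\frac{e_{y'}(B)}{q+1}\right).
$$
This is the second line of (\ref{eq:action}).

\smallskip
(b) By \ref{para:stalks}(a) and the normalization of $\varphi_w$, the
coefficients of $\chi(B_w)$ satisfy the conditions in \ref{para:LV}. It remains
to prove bar-invariance, which we do by induction on $l(w)$, starting from
$\chi(R)=a_e$. If $w\neq e$, choose $s\in\cL(w)$ and let $w'<w$ be the
corresponding pair. By (a) and (\ref{eq:decompose}),
$$
C_sA_{w'}=\sum_{z\in\cI,\ z\leq w}t_z(B_s\circ B_{w'})\,\chi(B_z).
$$
The left side is bar-invariant. So are the coefficients $t_z$, by Lemma
\ref{lem:eigen}, and the $\chi(B_z)$ with $z<w$, by induction. Finally
$t_w\neq0$, because $a_w$ occurs on the left by (\ref{eq:action}). Hence
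$\chi(B_w)$ is bar-invariant.
\end{proof}

\para{\em Proof of Theorem \ref{thm:twisted}.}
Let $E_y^\pm$ be the eigenspaces of the transpose of $\varphi_w$ on $E_y(B_w)$.
By \ref{para:stalks}(a) and Proposition \ref{prop:LV}(b),
$$
\sum_i\dim(E_y^\pm)^i\,v^{-i}=v^{-l(w)}P^\pm_{y,w}.
$$
For $y\leq z$ we have $E_z^\pm\subset E_y^\pm$ by (\ref{eq:nested}), which
proves (a).

The graded dimension of $H_z(B_x\circ B_y)$ is $\tilde h_{x,y,z}$. By
(\ref{eq:decompose}) and Proposition \ref{prop:LV}, the graded trace of
$\theta$ on it is $h^\sigma_{x,y,z}$. So the $h^\pm_{x,y,z}$ are the graded
dimensions of the eigenspaces of $\theta$, and (b) follows from Lemma
\ref{lem:eigen}. \qed

\section{Questions}

\para
Is Theorem \ref{thm:descents} the last word on a single structure constant?
More precisely, given a finite Coxeter group $W_I$ and a unimodal $g\in A$, can
one find $W$ containing $W_I$ as a standard parabolic subgroup, and $x,y,z$
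with $\cR(x)\cap\cL(y)=I$, such that $h_{x,y,z}=\pi_Ig$?

\para
Elias and Williamson relate in \cite{EW2} that they first hoped to reach
Soergel's conjecture through the Bott--Samelson case of Theorem
\ref{thm:hodge}. Our proof goes the other way, since it relies on
(\ref{eq:hom}), (G) and (R). It would be interesting to know whether the
functors $\Phi^\flat$ can be used to treat Bott--Samelson bimodules directly,
and whether they lead to a version with several weights of the local Hodge
theory of \cite{W2}.

\end{document}
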